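\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}

\newcommand{\D}{\mathrm D}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\TV}{TV}

\title[Divergence of ENO Schemes]{Divergence of ENO Schemes:\\
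Nested Sawtooth Modes and the Failure of Self-Stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 65M12, 35L65; Secondary 65M06, 65M08}

\begin{document}

\begin{abstract}
The essentially non-oscillatory (ENO) schemes of Harten, Engquist, Osher,
and Chakravarthy and of Shu and Osher have been in use since the late 1980s.
Above second order, it has remained unproved that they are stable or
convergent, even for linear advection with smooth data.

We show that they are neither. We give one explicit compactly supported
$C^\infty$ function for which the ENO approximations of linear advection
tend to infinity in $L^1$ as the mesh is refined. It works for every order
$k\ge3$, every explicit Runge--Kutta method with nonnegative coefficients,
and every fixed Courant number, however small. It also works for the
original exact-evolution scheme, with the single exception of order three at
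Courant number $1/2$. The cause is an open cone of oscillatory sequences on
which ENO selects the downwind stencil, and this stencil amplifies the
oscillation that selected it. For $k\ge4$, exponential blowup at fixed
positive times is generic in an open set of smooth periodic data, and it
occurs for analytic and for monotone data. For nonlinear scalar laws,
arbitrarily small smooth perturbations of a constant produce oscillations of
fixed amplitude and unbounded total variation. For the Euler equations they
destroy positivity of the density. The semidiscrete schemes are unstable in
total variation and in $\ell^p$ for $p<\infty$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The least that one asks of a numerical method for the conservation law
\begin{equation}\label{eq:cl}
u_t+f(u)_x=0,\qquad u(\cdot,0)=u_0,
\end{equation}
is that it converge when the solution is smooth. For linear methods, the
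Lax--Richtmyer theorem \cite{LR} reduces this to stability. High-order
shock-capturing methods are nonlinear even when the equation is linear. The
prototype is the essentially non-oscillatory (ENO) method of Harten,
Engquist, Osher, and Chakravarthy \cite{HEOC}, put into Runge--Kutta form by
Shu and Osher \cite{SO1,SO2}. It reconstructs the solution in each cell on a
stencil that is grown, one cell at a time, toward the smaller divided
difference.

At orders $k\le2$ the ENO schemes are total variation diminishing under the
usual time-step restrictions, and they converge for linear advection; see
\cite{Fj}. At higher orders, the rigorous results concern the reconstruction
and not the evolution. Reconstructing a fixed piecewise smooth function
increases its total variation by at most $O(h^k)$ \cite{HOEC}. Fjordholm,
Mishra, and Tadmor \cite{FMT} proved that reconstructed jumps have the sign
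of the underlying jumps and are bounded by a multiple of them. Li and Wu
\cite{LW} recently determined the orders at which these jumps satisfy the
ENO--TV inequality. The last two results serve the convergence theory of the
TeCNO schemes \cite{TECNO}, where ENO enters only through a diffusion term.
For the ENO schemes themselves, two questions have remained open:
\begin{enumerate}[label=\textup{(Q\arabic*)},leftmargin=3em,itemsep=0.3em]
\item \emph{Are ENO schemes of order $k\ge3$ total variation bounded, or
stable in some $L^p$ norm?}
\item \emph{Do they converge, at least for linear advection with smooth
data?}
\end{enumerate}

The difficulty is that some of the available stencils give linearly unstable
schemes, and smooth data such as $e^{-x}$ select them. Early experiments
\cite{Harten,HOEC} suggested that the method \emph{stabilizes itself}: a
growing error first shows in the highest differences, the stencils begin to
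switch, and the growth stops. Rogerson and Meiburg \cite{RM} then found
numerically that the errors for $\sin^4$ data cease to decay at the design
rate on fine meshes. Shu \cite{Shu} studied this as a degeneracy of accuracy
and proposed a biased stencil choice. We know of no proof of convergence or
of divergence. The convergence theorem for weighted ENO schemes and smooth
solutions \cite{JS} needs a smooth numerical flux, and the ENO flux is
discontinuous.

In this paper we answer both questions in the negative. \emph{The proof
rests on a class of oscillations that select the very stencil that amplifies
them.} These are sawtooth sequences whose amplitude decreases in the
direction of the flow. On them, every ENO comparison at every level is
decided strictly in favor of the downwind side. For $k\ge3$ the downwind
scheme amplifies the sawtooth, and we show that it preserves the decrease of
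the amplitude for a number of steps proportional to the length of the
pattern. A smooth function whose local frequency tends to infinity can
contain such a pattern on every fine mesh.

Two earlier ideas lie behind this approach. Nearly sawtooth sequences were
used in \cite{FMT} to show that the bound on reconstructed jumps is sharp.
Testing ENO on long blocks where adaptivity becomes trivial is the method of
\cite{LW}, whose blocks are polynomial. Both are static arguments, whereas
we follow the selection through time.

We first fix the schemes. Let $u_j^0$ be the average of $u_0$ over the cell
of width $h$ centered at $x_j=jh$. Let $p_j$ be the ENO reconstruction of
order $k$, with ties resolved in any way. The time step is $\lambda h$, with
$\lambda>0$ fixed, and one step reads
\begin{equation}\label{eq:rk}
\begin{gathered}
u^{n,i}=u^n+\lambda\sum_{i'<i}a_{ii'}\,\cL(u^{n,i'})\quad(1\le i\le s+1),
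\qquad u^{n+1}=u^{n,s+1},\\
\cL(u)_j=F_{j-1/2}-F_{j+1/2}.
\end{gathered}
\end{equation}
We assume $a_{ii'}\ge0$ and $\sum_{i'}a_{s+1,i'}=1$. This covers forward
Euler, the second- and third-order methods of \cite{SO1}, and the classical
fourth-order method. For the advection equation $u_t+u_x=0$ there are two
standard schemes.
\begin{itemize}[leftmargin=2.4em]
\item The \emph{Runge--Kutta scheme} has $F_{j+1/2}=p_j(x_{j+1/2})$. The
finite-difference scheme of \cite{SO2} is the same recursion.
\item The \emph{exact-evolution scheme} of \cite{HEOC} has $s=1$ and
$0<\lambda<1$, and $F_{j+1/2}$ is the mean of $p_j$ over
$[x_{j+1/2}-\lambda h,x_{j+1/2}]$.
\end{itemize}
We write $u_h$ for the numerical solution, regarded as a piecewise constant
function of $x$ and $t$. A set is \emph{residual} if it contains a countable
intersection of dense open sets.

\subsection{Divergence at every order above two}

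Define
\begin{equation}\label{eq:data}
\varphi_1(x)=e^{-1/(x(1-x))}\sin(x^{-3})\,\mathbf 1_{(0,1)}(x),
\qquad
\varphi_2(x)=e^{-(1+x^2)^{1/8}}\sin\bigl((1+x^2)^{3/4}\bigr).
\end{equation}
Then $\varphi_1\in C_c^\infty(\R)$, and $\varphi_2$ is a real-analytic
Schwartz function.

\begin{lettertheorem}[Divergence for smooth data]\label{thm:A}
Let $k\ge3$. Approximate $u_t+u_x=0$ by the Runge--Kutta scheme with any
$\lambda>0$, or by the exact-evolution scheme with $(k,\lambda)\ne(3,1/2)$.
There is $c>0$ such that the following hold.
\begin{enumerate}
\item Let $u_0=\varphi_1$. For every small $h$ there is a time of order
$h^{5/8}$ at which the numerical values alternate in sign and exceed
$\exp(ch^{-3/8})$ in modulus, on at least $ch^{-3/8}$ consecutive cells in
$(0,1)$. Hence, for every $T>0$,
\begin{equation}\label{eq:blowup}
\lim_{h\to0}\|u_h\|_{L^1((0,1)\times(0,T))}=\infty,
\qquad
\lim_{h\to0}\,\sup_{t\le T}\TV(u_h(t))=\infty .
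\end{equation}
\item Let $u_0=\varphi_2$. For every $t>0$ and all sufficiently small $h$,
the total variation and all $L^p(\R)$ norms of $u_h(t)$, $1\le p\le\infty$,
exceed $e^{ct/h}$.
\item For a residual set of data in the space of $C^\infty$ functions
supported in $[0,1]$, \eqref{eq:blowup} holds for every $T>0$ with
$\limsup$ in place of $\lim$.
\end{enumerate}
\end{lettertheorem}

In (i) and (ii) the data depend neither on the scheme nor on the mesh, and
no sequence of meshes gives convergence. Part (i) is local, so it also holds
on a periodic domain.

\subsection{Failure of self-stabilization}

The functions \eqref{eq:data} oscillate infinitely often. Our second theorem
concerns the situation for which self-stabilization was proposed, namely a
minute error on a strictly monotone profile. Let $\T=\R/\mathbb Z$, and let
$1/h$ run through the integers.

\begin{lettertheorem}[Generic blowup near monotone profiles]\label{thm:B}
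Let $k\ge4$. Approximate $u_t+u_x=0$ by the Runge--Kutta scheme with any
$\lambda>0$, or by the exact-evolution scheme with $\lambda<1/2$. Suppose
that $u_*\in C^\infty(\T)$ satisfies, at some point $x_*$,
\begin{equation}\label{eq:signs}
u_*^{(l)}(x_*)\,u_*^{(l+1)}(x_*)<0\qquad(1\le l\le k-1).
\end{equation}
Then there are an open neighborhood $\cN$ of $u_*$ in $C^\infty(\T)$, an
interval $I\ni x_*$ on which all members of $\cN$ are strictly monotone, and
$\gamma,T_0>0$ with the following properties.
\begin{enumerate}
\item For a residual set of $u_0\in\cN$ and every $t\in(0,T_0]$,
\begin{equation}\label{eq:expgrowth}
\limsup_{h\to0}\;h\log\|u_h(t)\|_{L^1(I)}\ge\gamma t .
\end{equation}
\item For each $\tau\in(0,T_0)$, the real-analytic data that satisfy
\eqref{eq:expgrowth} for every $t\in[\tau,T_0]$ are dense in $\cN$.
\end{enumerate}
The bound \eqref{eq:expgrowth} survives any change of these data outside
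$I$. In particular, it holds for some monotone $C^\infty$ data on $\R$ that
are constant near $\pm\infty$.
\end{lettertheorem}

Condition \eqref{eq:signs} makes ENO select the downwind stencil near $x_*$
on fine meshes. It holds wherever $u_*=e^{-x}$. For $k=4$ it holds for
$u_*=\sin^4(\pi x)$ just to the left of a zero. Thus a generic small smooth
perturbation of either classical test problem blows up. The stencils do
switch when the error reaches size $h^k$, as the heuristic predicts. We show
that the switch only lowers the growth rate from that of order $k$ to that
of order $k-1$.

\subsection{Nonlinear conservation laws}

For \eqref{eq:cl}, the finite-volume ENO scheme is \eqref{eq:rk} with
$F_{j+1/2}=F(p_j(x_{j+1/2}),p_{j+1}(x_{j+1/2}))$, where $F$ is a continuous
consistent numerical flux. Let $f\in C^2(\R)$, and let $\Omega$ be a compact
interval on which $f'>0$. The case $f'<0$ follows by reflection. We make two
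assumptions.
\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=3em]
\item For $u_*\in\Omega$ and small $r$, the function $F(a,b)-f'(u_*)a$ has
Lipschitz constant $O(r)$ on $[u_*-r,u_*+r]^2$, uniformly in $u_*$.
\item The stability polynomial $R$ of the Runge--Kutta method satisfies
$R(3z/2)<R(z)^2$ for $0<z\le\lambda\sigma_k\max_\Omega f'$, where
$\sigma_k=\sum_{l=3}^k2^l/(l(l-1))$.
\end{enumerate}
The Godunov, Engquist--Osher, Roe, and local Lax--Friedrichs fluxes satisfy
(H1). Every method satisfies (H2) for small $\lambda$. The four methods named
after \eqref{eq:rk} satisfy it for all $\lambda$, because a Taylor polynomial
of $e^z$ obeys $R(2z)\le R(z)^2$ for $z\ge0$.

\begin{lettertheorem}[Spurious oscillations for nonlinear laws]\label{thm:C}
Let $k\ge3$, assume \textup{(H1)} and \textup{(H2)}, and let $u$ be the
entropy solution. There is $c>0$ such that the following hold.
\begin{enumerate}
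\item Let $u_*\in\Omega$ and $\varepsilon,T>0$. If
$u_0=u_*+\varepsilon\varphi_1$, then for all small $h$,
\[
\sup_{t\le T}\|u_h(t)-u(t)\|_{L^\infty}\ge c,
\qquad \sup_{t\le T}\TV(u_h(t))\ge ch^{-3/8}.
\]
If $u_0=u_*+\varepsilon\varphi_2$, then
$\sup_{t\le T}\|u_h(t)-u(t)\|_{L^1(\R)}\ge ch^{-1/2}$ for all small $h$.
\item For a residual set of continuous periodic data with values in the
interior of $\Omega$, and every $T>0$,
\[
\limsup_{h\to0}\,\sup_{t\le T}\|u_h(t)-u(t)\|_{L^1(\T)}\ge c .
\]
\end{enumerate}
\end{lettertheorem}

The constant $c$ does not depend on $\varepsilon$. For Burgers' equation and
small $\varepsilon$, the exact solution in (i) is smooth up to time $T$.

\subsection{Organization of the paper}

Section~\ref{sec:modes} introduces nested sawtooth modes and gives an exactly
solvable example. Sections~\ref{sec:smooth}, \ref{sec:monotone},
and~\ref{sec:nonlinear} prove Theorems~\ref{thm:A}, \ref{thm:B},
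and~\ref{thm:C}, and the last of these also treats the Euler equations.
Section~\ref{sec:mol} shows that instability persists without time
discretization. Section~\ref{sec:conclusion} records what remains open. The
appendix computes the cell averages of $\varphi_1$ and $\varphi_2$.

\section{ENO stencil selection and nested sawtooth modes}\label{sec:modes}

We compute the fluxes of the two stencils that will occur, and then identify
the sequences that force the downwind one.

\subsection{The downwind scheme}

Let $(Su)_j=u_{j+1}$ and $\D=S-1$. The stencil of cell $j$ is described by
its left endpoint $r$, initially $r=j$. At the levels $l=1,\dots,k-1$, the
ENO rule replaces $r$ by $r-1$ if
\begin{equation}\label{eq:rule}
|\D^lu_{r-1}|<|\D^lu_r|,
\end{equation}
and keeps $r$ if the opposite strict inequality holds. The polynomial $p_j$
has degree at most $k-1$ and matches the averages $u_r,\dots,u_{r+k-1}$. The
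\emph{downwind stencil} is the one with $r=j$.

Set $\nu=0$ for the Runge--Kutta scheme and $\nu=\lambda$ for the
exact-evolution scheme, and put
\[
\beta_l=\frac{1-\nu}{l!}\prod_{i=1}^{l-2}(i+\nu)>0\qquad(l\ge2).
\]

\begin{lemma}[Two fluxes]\label{lem:flux}
For $u_t+u_x=0$, the stencils with $r=j$ and $r=j-1$ give, respectively,
\[
F^{0}_{j+1/2}=u_j-\sum_{l=2}^k\beta_l\,(1-S)^{l-1}u_j,
\qquad
F^{1}_{j+1/2}=F^0_{j+1/2}-\beta_k\,(1-S)^ku_{j-1}.
\]
\end{lemma}

\begin{proof}
Let $\Pi(y)=\int_0^yp_j(x_{j-1/2}+hz)\,dz$. The flux is
$(\Pi(1)-\Pi(1-\nu))/\nu$, read as a limit when $\nu=0$. For $r=j$, Newton's
formula gives $\Pi(y)=\sum_{l=1}^k\binom yl\D^{l-1}u_j$. The polynomial for
$r=j-1$ agrees with this one at $y=0,\dots,k-1$. Comparing leading
coefficients, as in \cite{FMT}, shows that it is obtained by subtracting
$\binom yk\D^ku_{j-1}$. Both formulas now follow from
$\binom{1-\nu}{l}=(-1)^{l-1}\nu\beta_l$ for $l\ge2$.
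\end{proof}

Let $\cL_0$ be the linear operator obtained by using $F^0$ in every cell.
Then
\begin{equation}\label{eq:P}
\cL_0\bigl((-1)^jw_j\bigr)=(-1)^jP(S)w_j,
\qquad
P(z)=\frac1z\Bigl(\sum_{l=2}^k\beta_l(1+z)^l-(1+z)\Bigr).
\end{equation}
The growth rate of the sawtooth is $\sigma_k:=P(1)$. It satisfies
\begin{equation}\label{eq:sigma}
\sigma_3=\tfrac23(1-2\nu)(2+\nu),\qquad \sigma_k=\sigma_{k-1}+2^k\beta_k .
\end{equation}
Hence $\sigma_k>0$ when $k\ge3$, $\nu\le1/2$, and $(k,\nu)\ne(3,1/2)$. For
$\nu=0$ this is the number in (H2).

Define the stage polynomials by $R_i(z)=1+z\sum_{i'<i}a_{ii'}R_{i'}(z)$, so
that $R=R_{s+1}$. Their coefficients are nonnegative, $R_i(0)=1$, and
$R'(0)=1$. When $\sigma_k>0$, one downwind step therefore multiplies the
sawtooth by
\[
g:=R(\lambda\sigma_k)>1 .
\]

\subsection{Nested sawtooth modes}

We say that a sequence \emph{forces} a stencil in cell $j$ if ENO selects
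that stencil, under every tie rule, for this sequence and for all sequences
sufficiently close to it near $j$.

\begin{definition}[Nested sawtooth mode]
A sequence $u$ is \emph{nested} on an integer interval if, for one choice of
sign,
\[
\pm(-1)^j(u_j-u_{j+1})>0
\qquad\text{and}\qquad
\pm(-1)^j(u_j-u_{j+2})>0
\]
whenever the indices lie in that interval.
\end{definition}

Each term then lies strictly between the two preceding ones. The basic
example is $u_j=(-1)^jw_j$ with $w$ positive and strictly decreasing.

\begin{lemma}[Selection on nested modes]\label{lem:nested}
A sequence that is nested on $\{j-1,\dots,j+k-1\}$ forces the downwind
stencil in cell $j$.
\end{lemma}

\begin{proof}
The numbers $\alpha_i=\pm(-1)^i(u_i-u_{i+1})$ are positive, and
$\alpha_i-\alpha_{i+1}=\pm(-1)^i(u_i-u_{i+2})>0$. Therefore
$|\D^lu_i|=(1+S)^{l-1}\alpha_i$ decreases strictly in $i$ for every $l$, and
\eqref{eq:rule} is strictly reversed at every level.
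\end{proof}

A \emph{frozen scheme} is \eqref{eq:rk} with the stencil of each cell at each
stage prescribed in advance. The next lemma transfers computations from a
frozen scheme to the ENO scheme. It applies to nonlinear fluxes as well.

\begin{lemma}[Transfer]\label{lem:transfer}
Let $U$ solve a frozen scheme, and let $\cJ=\{j_0,\dots,j_1\}$. Suppose that,
at every stage of the first $n$ steps, $U$ forces the prescribed stencil in
every cell of $\cJ$. Then every ENO solution with $u^0=U^0$ on $\cJ$
satisfies
\[
u^n_j=U^n_j\qquad(j_0+nsk\le j\le j_1-nsk).
\]
These values of $u^n$ depend continuously on the data on $\cJ$ near $U^0$.
\end{lemma}

\begin{proof}
The value $\cL(u)_j$ involves only $u_{j-k},\dots,u_{j+k}$ and the stencils
of the cells $j-1,j,j+1$. Those stencils are selected from the same values.
Each evaluation of $\cL$ thus shortens the interval of agreement by at most
$k$ cells at either end. The frozen scheme is continuous and forcing is an
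open condition, so the hypothesis persists under small changes of the data
on $\cJ$.
\end{proof}

\subsection{An exactly solvable example at third order}

Take $k=3$, the three-stage third-order method of \cite{SO1}, and
$\lambda=1/2$. Then $P(z)=-\frac1{3z}+\frac12+z+\frac{z^2}6$ and $g=157/81$.
Let
\[
u_j^0=(-1)^j\Bigl(1-\frac j{1000}\Bigr)\qquad(0\le j\le950),
\]
with arbitrary values elsewhere. The downwind scheme multiplies a linear
envelope by $g$ in each step and moves it to the left by
$\lambda R'(\lambda\sigma_3)P'(1)/g=255/314$ of a cell. The inner stages move
it by less. For $50$ steps it stays positive and decreasing up to $j=952$.
Lemmas~\ref{lem:nested} and~\ref{lem:transfer} give, for the ENO solution,
\[
u^{50}_{500}=\Bigl(\frac{157}{81}\Bigr)^{50}
\Bigl(\frac12-\frac{51}{1256}\Bigr)>10^{14}.
\]

\section{Divergence for smooth data}\label{sec:smooth}

The example uses data tied to one mesh. A fixed smooth function has a
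sawtooth component that vanishes faster than every power of $h$. To overcome
this, the nested pattern must persist for many more than $\log(1/h)$ steps,
and its envelope will not be linear.

\subsection{Persistence of analytic envelopes}

\begin{definition}[Packet]
Let $K,L\ge1$ and $\delta>0$. A sequence contains a
\emph{$(K,L,\delta)$-packet} if, after a shift of the index and possibly a
change of sign,
\[
u_j=(-1)^j\delta\,W(j/L)\qquad(|j|\le L),
\]
where on $[-1,1]$ we have $W\ge1/K$, $W'\le-1/K$, and
$|W^{(m)}|\le K^{m+1}m!$ for all $m\ge0$.
\end{definition}

The next proof uses analyticity to control an unstable difference scheme for
a finite time, a principle that goes back to Dahlquist \cite{Dahlquist}.

\begin{proposition}[Persistence]\label{prop:packet}
Let $\sigma_k>0$. There are $c_0,L_0>0$, depending only on $K$ and the
scheme, with the following property. Suppose that the data contain a
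$(K,L,\delta)$-packet with $L\ge L_0$, and write the stages of the downwind
scheme as $U^{n,i}_j=(-1)^j\delta g^nR_i(\lambda\sigma_k)\,w^{n,i}_j$. Then,
for $n\le c_0L$ and $|j|\le3L/4$,
\begin{equation}\label{eq:envelope}
\frac1{2K}\le w_j^{n,i}\le2K,
\qquad
\frac1{2KL}\le w^{n,i}_j-w^{n,i}_{j+1}\le\frac{2K^2}L .
\end{equation}
For $n\le c_0L$ and $|j|\le L/2$, the ENO solution satisfies
\begin{equation}\label{eq:growth}
(-1)^ju_j^n\ge\frac{\delta g^n}{2K}.
\end{equation}
\end{proposition}

\begin{proof}
The Laurent polynomial $G_i(z)=R_i(\lambda P(z))/R_i(\lambda\sigma_k)$ equals
$1$ at $z=1$. Hence $G_i(S)=1+B_i(S)\D$, where $B_i$ is a Laurent polynomial
with exponents between $-sk$ and $sk-1$. Let $b$ bound the sum of the
absolute values of the coefficients of every $B_i$. With $w_j=W(j/L)$,
multiplying out gives
\[
w^{n,i}=G_i(S)G_{s+1}(S)^nw=w+\sum_{m=1}^{n+1}C_m(S)\D^mw .
\]
The absolute values of the coefficients of $C_m$ sum to at most
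$\binom{n+1}mb^m\le((n+1)b)^m/m!$, and the $m$th term involves shifts by at
most $msk$. Choose $c_0$ and $L_0$ so that $(n+1)sk+1\le L/4$. Then only
indices of the packet occur, and for these
$|\D^mw|\le K^{m+1}m!\,L^{-m}$. With $\theta=(n+1)bK/L$, we obtain
\[
|w^{n,i}_j-w_j|\le K\sum_{m\ge1}\theta^m,
\qquad
|\D w^{n,i}_j-\D w_j|\le\frac{K^2}L\sum_{m\ge1}(m+1)\theta^m .
\]
For small $c_0$ and large $L_0$, the right-hand sides are at most $1/(2K)$
and $1/(2KL)$. Since $1/K\le w\le K$ and $1/(KL)\le-\D w\le K^2/L$, this
proves \eqref{eq:envelope}. Every stage of $U$ is therefore nested on
$|j|\le3L/4$. By Lemmas~\ref{lem:nested} and~\ref{lem:transfer}, $u^n=U^n$ on
$|j|\le L/2$, and \eqref{eq:growth} follows.
\end{proof}

\subsection{Packets in a fixed function}

On each fine mesh, the functions \eqref{eq:data} contain a packet near the
point $\xi$ where their local frequency is $\pi/h$. Here $\asymp$ denotes
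comparability up to absolute constants.

\begin{lemma}[Packets in $\varphi_1$ and $\varphi_2$]\label{lem:chirp}
There is an absolute constant $K$ such that, for all small $h$, the cell
averages of $\varphi_1$ and of $\varphi_2$ contain a $(K,L,\delta)$-packet
within distance $O(Lh)$ of a point $\xi>0$, where
\[
\begin{array}{llll}
\varphi_1:&L\asymp h^{-3/8},&\log(1/\delta)\asymp h^{-1/4},&\xi\asymp h^{1/4};\\[1mm]
\varphi_2:&L\asymp h^{-3/2},&\log(1/\delta)\asymp h^{-1/2},&\xi\asymp h^{-2}.
\end{array}
\]
The same is true of the sequences read from right to left.
\end{lemma}

The proof is in Appendix~\ref{app:chirp}. What matters is that
$\log(1/\delta)=o(L)$ in both cases.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The exact-evolution scheme translates the reconstruction by $\lambda h$ and
averages it. Such a translation is a shift by one cell followed by a
translation by $-(1-\lambda)h$, and the ENO rule is symmetric under
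reflection up to ties. Thus $(n,j)\mapsto u^n_{n-j}$ solves the
exact-evolution scheme with Courant number $1-\lambda$. By the last assertion
of Lemma~\ref{lem:chirp}, we may assume $\nu\le1/2$. Then $\sigma_k>0$ by
\eqref{eq:sigma}.

For (i), apply \eqref{eq:growth} with $n=\lfloor c_0L\rfloor$. The time
$n\lambda h$ is of order $h^{5/8}$, and
$\delta g^n/(2K)\ge\exp(ch^{-3/8})$. A space-time cell has area
$\lambda h^2$, so \eqref{eq:blowup} follows.

For (ii), take $n=\lfloor t/(\lambda h)\rfloor$. Then $n\le c_0L$ for small
$h$, and $\log(\delta g^n)=t\log g/(\lambda h)-O(h^{-1/2})$.

For (iii), consider the functions $v+\varepsilon\varphi_1$ with
$v\in C_c^\infty((0,1))$ and $\varepsilon>0$. They are dense, and they equal
$\varepsilon\varphi_1$ near the origin, so the proof of (i) applies to them.
Given such a function and an integer $M$, both quantities in
\eqref{eq:blowup} with $T=1/M$ exceed $M$ for some $h<1/M$. By
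Lemma~\ref{lem:transfer}, this remains true for nearby data. It therefore
holds on a dense open set, and we intersect these sets over $M$.
\end{proof}

\begin{remark}[Biased selection]
The modified scheme of \cite{Shu} weights one side of \eqref{eq:rule} by a
fixed factor $b>1$. Let $0<q<1/b$, and let $u_j^0=(-q)^j$ for $j\ge0$ and
$u_j^0=0$ for $j<0$. The compared differences have ratio $1/q$, so the
downwind stencil is still selected. That selection reads only the cells
$i\ge j-1$, so each stage loses two cells on the left. If $P(q)>0$, then
$u^n_{2sn}=(q^{2s}R(\lambda P(q)))^n$. Since $P(q)\to\infty$ as $k\to\infty$,
for fixed $b$, $\lambda$, and time integrator the biased scheme has
exponentially growing solutions at all sufficiently high orders.
\end{remark}

\section{Monotone profiles and the failure of self-stabilization}
\label{sec:monotone}

We now follow a sawtooth that starts exponentially small on a monotone
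background. It passes through three regimes. At first the background selects
the downwind stencil. Once the sawtooth exceeds size $h^k$, the cells pair up
and share stencils. When its envelope becomes steeper than the background,
the sequence is nested and the downwind stencil returns. A change of regime
that took place at different stages in different cells could destroy the
pattern. We therefore tune the data so that each change occurs at once on a
whole interval.

Throughout this section the hypotheses of Theorem~\ref{thm:B} hold. After a
change of sign, $(-1)^lu_*^{(l)}(x_*)>0$ for $1\le l\le k$. By
\eqref{eq:sigma},
\[
\sigma:=\sigma_k>\sigma':=\sigma_{k-1}>0 .
\]
This is the only place where $k\ge4$ is needed.

\subsection{Paired stencils}

Let $1/h$ be even. Let $E$ be the space of real trigonometric polynomials of
degree at most $d$, with any norm. Error terms refer to $h\to0$ with $d$
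fixed. On $E$, the shift $S$ acts as $e^{h\partial_x}$. A pair $(m,w)\in E^2$
represents the sequence
\[
u_j=m(x_j)+(-1)^jw(x_j).
\]
The \emph{paired stencil} has $r=j$ for odd $j$ and $r=j-1$ for even $j$. We
write $\mu[m]=(-\tfrac12)^km^{(k)}$.

\begin{lemma}[Selection on a monotone background]\label{lem:selection}
Fix a compact interval $I$ and $\eta>0$. Let $m$ and $\psi$ range over a
bounded subset of $E$, subject to $\psi\ge\eta$, $-\psi'\ge\eta$, and
$(-1)^lm^{(l)}\ge\eta$ for $1\le l\le k$ on $I$. For $a>0$, put
\[
w=a\psi,\qquad X=\frac{w}{h^k\mu[m]},\qquad Y=\frac{w'}{m'} .
\]
If $h$ is small, independently of $a$, then at every $x_j\in I$ the sequence
$(m,w)$ forces
\begin{enumerate}
\item the downwind stencil if $X\le1-\eta$ or $Y\ge1+\eta$;
\item the paired stencil if $X\ge1+\eta$ and $Y\le1-\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
At level $l\le k-1$ we have $(1-S)^lu_r=M_r+(-1)^rW_r$, where $M=(1-S)^lm$
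and $W=(1+S)^lw$. Both are positive and strictly decreasing near $x_j$. If
$r$ is odd, then $M_{r-1}+W_{r-1}>|M_r-W_r|$. Thus an odd left endpoint never
moves.

If $r$ is even, then \eqref{eq:rule} reads $|M_{r-1}-W_{r-1}|<M_r+W_r$. This
is the pair of conditions
\[
M_{r-1}-M_r<W_{r-1}+W_r,\qquad W_{r-1}-W_r<M_{r-1}+M_r .
\]
By Taylor expansion at $x_j$, they take the form
\begin{align}
w&>(h/2)^{l+1}|m^{(l+1)}|\,(1+O(h)),\tag{$A_l$}\\
|w'|&<(h/2)^{l-1}|m^{(l)}|\,(1+O(h)),\tag{$B_l$}
\end{align}
uniformly in $a$. An even cell is forced to $r=j-1$ if both hold at some
level. It is forced to $r=j$ if one of them is strictly reversed at each
level.

If $X\le1-\eta$, then $a=O(h^k)$ and every $(A_l)$ is reversed. If
$Y\ge1+\eta$, then $a$ is bounded below and every $(B_l)$ is reversed. This
proves (i). In case (ii), $(A_{k-1})$ and $(B_1)$ hold. Both conditions then
hold at level $k-1$ if $a\le h^{k-3/2}$, and at level $1$ if $a\ge h^{3/2}$.
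Otherwise they hold at a level $2\le l\le k-2$ with
$h^{l+1/2}\le a\le h^{l-1/2}$.
\end{proof}

Let $\cL_1$ be the linear operator given by the paired stencils. By
Lemma~\ref{lem:flux}, its flux exceeds $F^0$ in the even cells by $e(x_j)$,
where $e=\beta_kS^{-1}\bigl((1+S)^kw-(1-S)^km\bigr)$. Both operators
therefore preserve $E^2$:
\begin{align*}
\cL_0(m,w)&=\bigl(\cL_0m,\;P(S)w\bigr),\\
\cL_1(m,w)&=\bigl(\cL_0m+\tfrac12(S^{-1}-1)e,\;
P(S)w-\tfrac12(1+S^{-1})e\bigr).
\end{align*}
Their first components are $O(h\|m\|+h\|w\|)$. Since
$2^k\beta_k=\sigma-\sigma'$, their second components are
\begin{equation}\label{eq:second}
\begin{aligned}
\cL_0:&\quad \sigma w+O(h\|w\|),\\
\cL_1:&\quad \sigma'w+(\sigma-\sigma')h^k\mu[m]+O(h\|w\|+h^{k+1}\|m\|).
\end{aligned}
\end{equation}
A full step with $\cL_0$ acts on $m$ and on $w$ by
\begin{equation}\label{eq:fullstep}
1-\lambda h\partial_x+O(h^2)
\qquad\text{and}\qquad
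g\bigl(1+v\lambda h\partial_x+O(h^2)\bigr),
\end{equation}
respectively, where $v=R'(\lambda\sigma)P'(1)/g$.

\subsection{Two scalar models}\label{sec:models}

The thresholds $X=1$ and $Y=1$ are described by two scalar recursions. The
choices made here depend only on $u_*$, $x_*$, and the scheme. Put
$\Lambda=\max_iR_i(\lambda\sigma)$.

The \emph{entry model} is \eqref{eq:rk} for a scalar $\rho>0$, with $\cL$
replaced by
\[
\rho\longmapsto\min\{\sigma\rho,\;\sigma'\rho+\sigma-\sigma'\}.
\]
Its stage values $\rho^{n,i}$ tend to infinity with $n$. Each is a strictly
increasing function of the starting value. We can therefore choose a starting
value $\rho_*\in(0,1/(2\Lambda))$ for which no stage value equals $1$. Give a
stage the label $0$ if $\rho^{n,i}<1$, and the label $1$ otherwise.

If the branch of the minimum is fixed by these labels, the stage values
become affine functions $\alpha^{n,i}(\rho+b^{n,i})$ of the starting value
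$\rho$, with $b^{n,i}\ge0$. Write $\alpha^n=\alpha^{n,1}$ and $b^n=b^{n,1}$.
Then $\alpha^n$ increases, and
$1\le\alpha^n\le\alpha^{n,i}\le\Lambda\alpha^n$. For large $n$ all labels
are $1$, and $\rho+(\sigma-\sigma')/\sigma'$ evolves linearly. From then on,
$\alpha^{n+1}=R(\lambda\sigma')\alpha^n$, and
$b^{n,i}+(\sigma-\sigma')/(\sigma'\alpha^{n,i})$ is constant. Hence the
$b^{n,i}$ converge to a limit $b_\infty$ and lie in a bounded interval
$[0,\bar b]$.

Choose a trigonometric polynomial $\rho_0$ with $\rho_0(x_*)=\rho_*$, and set
\[
\psi_b=\mu[u_*]\,(\rho_0+b).
\]
We take $\rho_0'(x_*)$ so negative that $\psi_b'(x_*)<0$ for
$0\le b\le\bar b$.

The \emph{exit model} is \eqref{eq:rk} for a scalar $y>0$, with $\cL(y)$
replaced by $\sigma'y$ for $y<1$ and by $\sigma y$ for $y\ge1$. Its stage
values $y^{n,i}$ tend to infinity. Their ratios to the starting value belong
to a fixed countable set. We can therefore choose a starting value $y_*>0$
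for which no stage value equals $1$ and
\begin{equation}\label{eq:ystar}
\Lambda y_*\max_{0\le b\le\bar b}
\frac{\psi_b'(x_*)}{\psi_{b_\infty}'(x_*)}<\frac12 .
\end{equation}
Give a stage the label $1$ if $y^{n,i}<1$, and the label $0$ otherwise. Only
finitely many of these labels are $1$.

Fix $\eta\in(0,1/8)$ such that no stage value of either model lies in
$[1-4\eta,1+4\eta]$. For a function $m_0$ and a time $t_1$, put
\[
\tilde\psi_b=\mu[m_0(\cdot-t_1)]\,(\rho_0+b).
\]
Choose $\cN$, a compact interval $I$ centered at $x_*$, and
$T_0\le\lambda|I|/(8sk)$ so small that the following holds. For all
$m_0\in\cN$, $x\in I$, $t,t_1\in[0,T_0]$, and $b\in[0,\bar b]$, the numbers
\begin{equation}\label{eq:close}
m_0^{(l)}(x-t)\ \ (1\le l\le k),\qquad
\tilde\psi_b(x+v(t-t_1)),\qquad \tilde\psi_b'(x+v(t-t_1))
\end{equation}
agree with $u_*^{(l)}(x_*)$, $\psi_b(x_*)$, and $\psi_b'(x_*)$ up to a
relative error $\eta/2$. Finally, set $\gamma=(\log g)/(3\lambda)$.

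\subsection{Passage through the three regimes}

\begin{proposition}[Blowup from an exponentially small perturbation]
\label{prop:passage}
Let $m_0\in\cN$ be a trigonometric polynomial, and let $0<t_1<T_0/2$. Along a
sequence of even integers $1/h\to\infty$, there are trigonometric polynomials
$\chi_h$ with the following properties.
\begin{enumerate}
\item The degree of $\chi_h$ is $1/(2h)+O(1)$, and the absolute values of its
Fourier coefficients sum to $O(e^{-3\gamma t_1/h})$.
\item For $u_0=m_0+\chi_h$, and for all data sufficiently close to it in
$L^\infty(I)$,
\begin{equation}\label{eq:passage}
\|u_h(t)\|_{L^1(I)}>e^{\gamma t/h}\qquad(2t_1\le t\le T_0).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the mesh, the data, and a frozen scheme.}
Choose $d$ so that $E$ contains $m_0$ and all $\tilde\psi_b$. For a large
integer $q$, let $1/h$ be an even integer nearest to
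$\bigl(\alpha^q\psi_{b_\infty}'(x_*)/(y_*u_*'(x_*))\bigr)^{1/k}$. As
$q\to\infty$,
\begin{equation}\label{eq:match}
h\to0,\qquad q=O(\log(1/h)),\qquad
h^k\alpha^q\,\frac{\psi_{b_\infty}'(x_*)}{u_*'(x_*)}\to y_* .
\end{equation}
Put $N=\lfloor t_1/(\lambda h)\rfloor$. Give all stages of the first $N$
steps the label $0$. Give the next $q$ steps the labels of the entry model,
and all later steps the labels of the exit model. The frozen scheme uses
$\cL_0$ or $\cL_1$ according to the label.

Let $m^0=m_0+O(h^2)\in E$ be the moving average of $m_0$ over one cell. By
\eqref{eq:fullstep}, $R(\lambda P(S))$ is invertible on $E$, and we set
\[
w^0=R(\lambda P(S))^{-N}\bigl(h^k\tilde\psi_0\bigr)
=\sum_{|\kappa|\le d}c_\kappa e^{2\pi\mathrm i\kappa x}.
\]
Here $c_\kappa=O(g^{-N})=O(e^{-3\gamma t_1/h})$. The function
\[
\chi_h(x)=\operatorname{Re}\sum_{|\kappa|\le d}c_\kappa\,
\frac{\pi(\kappa h+\frac12)}{\sin\pi(\kappa h+\frac12)}\,
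e^{2\pi\mathrm i(\kappa+1/(2h))x}
\]
has cell averages $(-1)^jw^0(x_j)$ and satisfies (i).

\emph{Step 2: the frozen solution.}
We claim that, uniformly over the stages $(n,i)$ with $t=n\lambda h\le T_0$,
\begin{equation}\label{eq:asymptotics}
m=m_0(\cdot-t)+o(1),\qquad
w=a\bigl(\tilde\psi_b(\cdot+v(t-t_1))+o(1)\bigr)\qquad\text{in }E,
\end{equation}
where
\[
(a,b)=\begin{cases}
\bigl(h^kg^{n-N}R_i(\lambda\sigma),\;0\bigr),&n<N,\\
\bigl(h^k\alpha^{p,i},\;b^{p,i}\bigr),&n=N+p,\ \ 0\le p<q,\\
\bigl(h^k\alpha^qy^{p,i}/y_*,\;b_\infty\bigr),&n=N+q+p,\ \ p\ge0.
\end{cases}
\]
In the first range, the claim follows by iterating \eqref{eq:fullstep} at
most $O(1/h)$ times in the fixed space $E$. This range ends with
$m^N=m_0(\cdot-t_1)+O(h)$ and $w^N=h^k\tilde\psi_0$.

In the second range, put $z^p=w^{N+p}/(h^k\alpha^p)-\tilde\psi_{b^p}$, so
that $z^0=0$. As long as $\|z^p\|\le1$, \eqref{eq:match} gives
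$\|w\|=O(1)$, and hence $m=m_0(\cdot-t_1)+O(h(1+p))$. Suppose that we drop
the error terms in \eqref{eq:second} and replace $m$ by $m_0(\cdot-t_1)$.
Then $h^k\alpha^{p,i}\tilde\psi_{b^{p,i}}$ solves the stage equations
exactly, and the homogeneous part of one step is multiplication by
$\alpha^{p+1}/\alpha^p$. The neglected terms are
$O(h\|w\|+h^{k+1}(1+p))$. Therefore
\[
z^{p+1}=z^p+O(h(1+p)).
\]
By induction, $z^p=O(hq^2)=o(1)$ for $p\le q$, and the same estimate holds at
the inner stages. Since $t-t_1=o(1)$ in this range, \eqref{eq:asymptotics}
follows.

The third range starts with $\|w\|$ of order one, and $b^q\to b_\infty$. The
label $1$ occurs there only during a fixed number of steps. In these steps
the term $h^k\mu[m]$ is negligible and $m$ changes by $O(h)$, so $w$ follows
the exit model with relative error $o(1)$. Afterward \eqref{eq:fullstep}
applies again. This proves the claim.

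\emph{Step 3: ENO selects the frozen stencils.}
By \eqref{eq:close} and \eqref{eq:asymptotics}, the hypotheses of
Lemma~\ref{lem:selection} hold on $I$ at every stage, with a fixed positive
constant in place of $\eta$. For small $h$, the quantities $X$ and $Y$ differ
from
\[
X_*=ah^{-k}(\rho_*+b),\qquad Y_*=a\,\psi_b'(x_*)/u_*'(x_*)
\]
by factors between $\frac{1-\eta}{1+\eta}$ and $\frac{1+\eta}{1-\eta}$. Such
factors cannot carry a number from outside $[1-4\eta,1+4\eta]$ into
$(1-\eta,1+\eta)$.

In the first range, $X_*\le\Lambda\rho_*<1/2$. In the second range,
$X_*=\rho^{p,i}$, while $Y_*<1/2$ by \eqref{eq:ystar} and \eqref{eq:match}.
In the third range, $X_*\to\infty$ uniformly, and $Y_*=y^{p,i}(1+o(1))$. In
every case, Lemma~\ref{lem:selection} shows that the downwind stencil is
forced at the stages labeled $0$, and the paired stencil at those labeled
$1$.

Apply Lemma~\ref{lem:transfer} to the cells contained in $I$. By the choice
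of $T_0$, the ENO solution equals the frozen solution on the middle half of
$I$ up to time $T_0$. For $t\ge2t_1$ and $n=\lfloor t/(\lambda h)\rfloor$,
\[
a\ge cg^{\,n-N-q}\ge c'h^{C}e^{3\gamma(t-t_1)/h}
\ge c'h^Ce^{3\gamma t/(2h)} .
\]
Since $m$ stays bounded, \eqref{eq:passage} holds for small $h$. It persists
for nearby data by the continuity in Lemma~\ref{lem:transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix $t_1\in(0,T_0/2)$. Let $\mathcal X$ be either $C^\infty(\T)$ or the
Banach space of real-analytic functions with norm
$\sum_\kappa|\hat u(\kappa)|e^{\pi\gamma t_1|\kappa|}$. In both spaces the
trigonometric polynomials are dense, and $\chi_h\to0$ by
Proposition~\ref{prop:passage}(i). For each integer $M$, the data that
satisfy \eqref{eq:passage} for some $h<1/M$, however they are changed outside
$I$, therefore contain a dense open subset of $\cN\cap\mathcal X$.
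Intersecting over $M$ gives a residual subset on which \eqref{eq:expgrowth}
holds for $2t_1\le t\le T_0$.

For (i), take $\mathcal X=C^\infty(\T)$ and intersect once more, over a
sequence $t_1\to0$. For (ii), take the analytic space with $t_1=\tau/2$. The
residual subset is dense in $\cN\cap\mathcal X$ by Baire's theorem, and hence
dense in $\cN$.
\end{proof}

\section{Nonlinear conservation laws}\label{sec:nonlinear}

Near a constant state, the scheme for \eqref{eq:cl} is a quadratic
perturbation of the scheme for advection. We use the familiar bootstrap from
linear to nonlinear instability, as in \cite{GS}. The additional point is
that the nested pattern has a margin of relative size only $1/L$. Translation
invariance lets us measure the nonlinear error on that scale.

\subsection{Growth to a fixed amplitude}

\begin{proposition}[Nonlinear persistence]\label{prop:nonlinear}
Let $k\ge3$, assume \textup{(H1)} and \textup{(H2)}, and fix $K$. There are
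$c_0,L_0,\delta_0>0$ with the following property. Let $u_*\in\Omega$ and
$g=R(\lambda f'(u_*)\sigma_k)$. If $u^0-u_*$ contains a
$(K,L,\delta)$-packet with $L\ge L_0$, then
\[
(-1)^j(u^n_j-u_*)\ge\frac{\delta g^n}{4K}
\qquad\text{for }|j|\le L/2,\quad n\le c_0L,\quad\delta g^n\le\delta_0 .
\]
These values depend continuously on the data near $u^0$.
\end{proposition}

\begin{proof}
Let $u_*+V$ solve the nonlinear scheme with downwind stencils. Let $U$ solve
the linear downwind scheme with Courant number $\lambda_*=\lambda f'(u_*)$
and $U^0=V^0$. Since $\lambda_*$ ranges over a compact subset of
$(0,\infty)$, all constants below are uniform in $u_*$. By (H1) and induction
on $i$,
\[
V^{n,i}=R_i(\lambda_*\cL_0)V^n+Q_i(V^n).
\]
Here $Q_i$ commutes with $S$, has stencil radius at most $sk$, and vanishes
at $0$. On sequences bounded by a small $r$, its Lipschitz constant in the
maximum norm is $O(r)$.

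Let $\cJ_n=\{j:|j|\le3L/4-nsk\}$, and define
\[
\|V\|_n=\max_{j\in\cJ_n}|V_j|+L\max_{j,\,j+2\in\cJ_n}|V_j-V_{j+2}| .
\]
Applying the Lipschitz bound to the pairs $(V,0)$ and $(V,S^2V)$ gives
\begin{equation}\label{eq:quadratic}
\|Q_i(V)\|_{n+1}\le C\|V\|_n^2
\end{equation}
when $\|V\|_n$ is small.

For $\nu=0$ we have $\beta_l=1/(l(l-1))$. The only negative coefficient of
$P$ in \eqref{eq:P} is then that of $z^{-1}$, which equals $-1/k$. The
absolute values of the coefficients of $\cL_0$ thus sum to
$\sigma_k+2/k\le\frac32\sigma_k$. Consequently,
\[
\|R(\lambda_*\cL_0)V\|_{n+1}\le\Gamma\|V\|_n,
\qquad \Gamma:=R(\tfrac32\lambda_*\sigma_k)<g^2,
\]
where the last inequality is (H2).

By \eqref{eq:envelope}, $\|U^n\|_n\le6K^2\delta g^n$. Put
$e_n=\|V^n-U^n\|_n$. As long as $e_n\le\delta g^n\le\delta_0$,
\eqref{eq:quadratic} gives $e_{n+1}\le\Gamma e_n+C(\delta g^n)^2$. Since
$e_0=0$,
\[
e_n\le\frac{C(\delta g^n)^2}{g^2-\Gamma}\le C'\delta_0\,\delta g^n .
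\]
For small $\delta_0$ this closes the induction, and it also gives
$\|V^{n,i}-U^{n,i}\|_{n+1}\le\delta g^n/(4K)$ at every stage. On the other
hand, \eqref{eq:envelope} gives
\[
(-1)^jU_j^{n,i}\ge\frac{\delta g^n}{2K},\qquad
(-1)^j\bigl(U^{n,i}_j-U^{n,i}_{j+2}\bigr)\ge\frac{\delta g^n}{KL}.
\]
Hence $V^{n,i}$ is nested on $\cJ_{n+1}$, and
$(-1)^jV^n_j\ge\delta g^n/(4K)$ there. Adjust $c_0$ and $L_0$ so that
$(2n+2)sk+1\le L/4$. Lemmas~\ref{lem:nested} and~\ref{lem:transfer} complete
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For (i), use the packet of Lemma~\ref{lem:chirp}, with its amplitude
multiplied by $\varepsilon$. Let $n$ be the largest integer with
$\delta g^n\le\delta_0$. Then $n=O(\log(1/\delta))=o(L)$ and
$n\lambda h\to0$. By Proposition~\ref{prop:nonlinear}, $u^n-u_*$ alternates
in sign and has modulus at least $\delta_0/(4Kg)$ on at least $L-1$
consecutive cells. On these cells $u=u_*+o(1)$, by finite speed of
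propagation and the maximum principle. The bounds follow from
$L\asymp h^{-3/8}$ for $\varphi_1$ and $Lh\asymp h^{-1/2}$ for $\varphi_2$.

For (ii), consider data that take constant values $u_\iota$ on finitely many
disjoint intervals $I_\iota$ of total length at least $1/2$. Such data are
dense. Fix a large $n$, and set $\delta_\iota=\delta_0g_\iota^{-n}$, where
$g_\iota=R(\lambda f'(u_\iota)\sigma_k)$. For small $h$, place in the middle
of $I_\iota$ the packet with
\[
W(z)=2-z,\qquad K=3,\qquad L=|I_\iota|/(3h),\qquad\delta=\delta_\iota .
\]
This is done by adding, on each cell of the packet, a tent function of height
at most $6\delta_\iota$. The perturbation is continuous, and it is
arbitrarily small when $n$ is large.

After $n$ steps, $|u_h-u_\iota|\ge\delta_0/12$ on cells of total length at
least $1/6-o(1)$, whereas $|u-u_\iota|\le6\delta_\iota$ there. The $L^1$
error at time $n\lambda h$ thus exceeds $\delta_0/80$. This persists for
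nearby data, by Proposition~\ref{prop:nonlinear} and the $L^1$ contraction of
entropy solutions. Hence, for every $M$ and on a dense open set of data, the
error exceeds $\delta_0/80$ for some $h<1/M$ at some time below $1/M$.
Intersecting over $M$ proves (ii).
\end{proof}

\subsection{The Euler equations}

\begin{corollary}[Loss of positivity]
Consider the Euler equations of an ideal gas with initial density
$1+\varepsilon\varphi_1$, where $0<\varepsilon\le1$, and with velocity and
pressure equal to $1$. Use the finite-volume scheme \eqref{eq:rk} with the
Godunov, Roe, or HLLC flux. Reconstruct the conserved, primitive, or local
characteristic variables by ENO of order $k\ge3$, resolving all ties to the
same side. For every $\lambda>0$ and all small $h$, a cell or interface value
of the density becomes nonpositive by a time $O(h^{5/8})$.
\end{corollary}

\begin{proof}
The states with velocity and pressure $1$ lie on a line in the space of
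conserved variables. Each reconstructed variable is an affine function of the
density on this line, and ENO commutes with affine maps of the data. The
reconstructed states therefore lie on the line as well. Two such states with
positive densities form a contact wave of speed $1$, for which all three
fluxes equal the physical flux of the left state. As long as all densities
are positive, the solution thus stays on the line, and the density obeys the
Runge--Kutta scheme for $u_t+u_x=0$. Theorem~\ref{thm:A}(i) then produces a
negative value.
\end{proof}

\section{The method of lines}\label{sec:mol}

Lemma~\ref{lem:transfer} relies on the finite numerical domain of dependence.
The semidiscrete scheme has none, and a change of stencil may spread quickly
through a pattern with a thin margin. We show that the scheme is nevertheless
unstable. The idea is to shield a long, nearly flat sawtooth by a steep one
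placed upstream.

Work on the unit grid, with $\nu=0$. A \emph{solution} is a family of
absolutely continuous functions $u_j$, bounded uniformly in $j$ on bounded
time intervals, such that $\dot u_j=F_{j-1/2}-F_{j+1/2}$ almost everywhere.
Here $F_{j+1/2}$ may be any convex combination of the values $p_j(x_{j+1/2})$
allowed by the different resolutions of ties. This includes solutions in the
sense of Filippov.

\begin{theorem}[Semidiscrete instability]\label{thm:mol}
Let $k\ge3$ and $\tau>0$, and let $\|\cdot\|$ be the total variation or an
$\ell^p$ norm with $1\le p<\infty$. There is a nonzero summable datum for
which every solution satisfies
\[
\|u(\tau)\|\ge\tfrac12e^{\sigma_k\tau}\|u(0)\| .
\]
On a mesh of width $h$, the worst-case amplification at time $t$ is thus at
least $\frac12e^{\sigma_kt/h}$.
\end{theorem}

\begin{proof}
For $q\in[1/2,1)$, the sequence
\[
U_j(t)=(-1)^j\bigl(e^{P(1/2)t}2^{-j}+e^{P(q)t}q^j\bigr)
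\]
solves $\dot U=\cL_0U$. Let $u_j(0)=U_j(0)$ for $j\ge-J$, and $u_j(0)=0$
otherwise. Put $v=u-U$ and $v_j^*=\max_{|i-j|\le k}|v_i|$. Constants may
depend on $k$ and $\tau$. They depend on $q$ only where indicated, and never
on $J$.

On $[0,\tau]$ we always have $|\dot v_j|\le C(v_j^*+2^{-j}+q^j)$. There is
also $c>0$ such that $v_j^*\le c2^{-j}$ makes $u$ nested on
$\{j-k,\dots,j+k\}$, in which case $\dot v_j=(\cL_0v)_j$. Since
$q^j\le2^{-j}$ for $j\le0$, these two facts give
\begin{equation}\label{eq:lip}
|\dot v_j|\le C_1v_j^*\qquad\text{if }j\le0\text{ or }v_j^*\le c2^{-j}.
\end{equation}
The same argument with the threshold $c_q(2^{-j}+q^j)$ gives
$|\dot v_j|\le C_qv_j^*$ for all $j$.

Let $Z(t)=\sup_j4^j|v_j(t)|$, so that $Z(0)\le2^{-J}$. Iterate the integral
form of $|\dot v_j|\le C_qv_j^*$. The remainder tends to zero, because
$|v_j|/(1+2^{-j})$ is bounded. Hence $Z$ is bounded on $[0,\tau]$, and then
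the same inequality shows that it is continuous. While $Z\le4^{-k}c$, we have
$v_j^*\le c2^{-j}$ for $j\ge0$. Then \eqref{eq:lip} holds for every $j$, and
Gronwall's inequality gives $Z(t)\le2^{-J}\exp(4^kC_1t)$. For a large $J$,
independent of $q$, it follows that $Z\le\min\{1,4^{-k}c\}$ on $[0,\tau]$.

Now let $q\to1$. The norm $A_q$ of $((-q)^j)_{j\ge0}$ tends to infinity,
while
\[
\|u(0)\|\le A_q+O(1),\qquad\|u(\tau)\|\ge e^{P(q)\tau}A_q-O(1).
\]
Since $P(q)\to\sigma_k$, the theorem follows.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The classical ENO schemes of order three and higher are not total variation
bounded, and at a fixed Courant number they do not converge for all smooth
data. Choosing the locally smoothest stencil controls the reconstruction but
not the evolution. On a decaying oscillation, the smoothest stencil is the
downwind one, and it amplifies the oscillation. From order four on, stencil
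switching does not stop this growth even when it begins at an exponentially
small amplitude on a monotone profile. A general convergence theorem must
therefore change the method, as weighted ENO \cite{JS} and TeCNO
\cite{TECNO,LW} do. Our results make no claim against those schemes.

Several questions remain. We do not know whether the semidiscrete scheme
diverges for a fixed smooth datum, since the data in Theorem~\ref{thm:mol}
depend on the mesh. The third-order Runge--Kutta scheme has $\sigma_2=0$, so
paired stencils are neutral and self-stabilization on monotone profiles is
not excluded. The third-order exact-evolution scheme at $\lambda=1/2$ is also
neutral on the sawtooth. For nonlinear fluxes, Theorem~\ref{thm:C} rules out
convergence uniformly in time, but it does not decide convergence in
space-time $L^1$. Finally, Theorem~\ref{thm:B} concerns generic perturbations
of $\sin^4(\pi x)$ and does not determine the behavior of that datum itself.

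\appendix

\section{Cell averages of the explicit data}\label{app:chirp}

\begin{proof}[Proof of Lemma~\ref{lem:chirp}]
Write either function as $A\sin\theta$, where $A$ is the exponential factor
in \eqref{eq:data}. For small $h$, define $\xi>0$ and $\ell>0$ by
\[
|\theta'(\xi)|=\pi/h,\qquad \ell^2\theta''(\xi)=12 .
\]
For $\varphi_1$ we have $\xi\asymp h^{1/4}$ and $\ell=\xi^{5/2}$. For
$\varphi_2$ we have $\xi\asymp h^{-2}$ and $\ell\asymp\xi^{1/4}$. In both
cases $h=o(\ell)$ and $\ell=o(\xi)$, so $\log A$ and $\theta$ are holomorphic
on the disc $|x-\xi|\le4\ell$. On that disc,
\[
\begin{array}{lll}
\varphi_1:&\ell\,|A'/A|=O(\xi^{1/2}),&\ell^3|\theta'''|=O(\xi^{3/2});\\[1mm]
\varphi_2:&\ell\,|A'/A|=O(\xi^{-1/2}),&\ell^3|\theta'''|=O(\xi^{-3/4}).
\end{array}
\]
All four bounds tend to zero. Put $\vartheta(x)=\theta(x)-\theta'(\xi)x$ and
$\omega=\vartheta(\xi)\in\R$. Uniformly for complex $|y|\le4$,
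\[
\frac{A(\xi+\ell y)}{A(\xi)}=1+o(1),\qquad
\vartheta(\xi+\ell y)=\omega+6y^2+o(1).
\]
Since $\theta(x_j+ht)=\vartheta(x_j+ht)\pm\pi(j+t)$, the cell averages near
$\xi$ equal $(-1)^jA(\xi)\,W_h((x_j-\xi)/\ell)$, where
\begin{align*}
W_h(y)&=\int_{-1/2}^{1/2}\frac{A(\xi+\ell y+ht)}{A(\xi)}\,
\sin\bigl(\vartheta(\xi+\ell y+ht)\pm\pi t\bigr)\,dt\\
&=\frac2\pi\sin(\omega+6y^2)+o(1)
\end{align*}
uniformly for complex $|y|\le3$. The functions $W_h$ are holomorphic and
uniformly bounded there.

As $y$ runs over $[1,2]$, the phase $6y^2$ increases by more than $2\pi$.
Choose $y_h\in[1,2]$ with $\omega+6y_h^2\equiv3\pi/4\pmod{2\pi}$. For real
$y$ with $|y-y_h|\le1/50$, the phase differs from $3\pi/4$ by less than
$1/2$. On this interval, Cauchy's estimates show that $W_h$ and $-W_h'$ are
bounded below by a positive absolute constant, and that
$|W_h^{(m)}|\le C^{m+1}m!$.

Let $x_{j_h}$ be a grid point nearest to $\xi+\ell y_h$, and set
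\[
L=\frac{\ell}{100h},\qquad\delta=A(\xi),\qquad
W(z)=W_h\Bigl(\frac{x_{j_h}-\xi}\ell+\frac z{100}\Bigr).
\]
This is a $(K,L,\delta)$-packet centered at $j_h$, with an absolute constant
$K$ and with the stated sizes of $L$ and $\delta$. The phase $\pi/4$ in place
of $3\pi/4$ gives an increasing envelope, and hence a packet for the reversed
sequence.
\end{proof}

For point values, the integral and the factor $2/\pi$ are simply omitted.
Theorem~\ref{thm:A} therefore holds for the finite-difference formulation as
well.

\end{document}
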